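\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label={\normalfont\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\BR}{\mathbb R}
\newcommand{\CM}{\mathcal M}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Unimodular random manifolds with negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a unimodular random $d$-manifold has sectional curvature at least $-a^2$ and Ricci curvature at most $-b^2$, then its base point is $\epsilon$-thin with probability at most $C\epsilon^\alpha$, where $\alpha=c(d)\,b^2/a^2$ and $C=C(d,a,b)$. For $d\geq 3$, the order $b^2/a^2$ of the exponent is optimal. The resulting weak* compactness theorem contains both compactness theorems of Ab\'ert and Biringer and answers their question about a common generalization, without the nonpositive sectional curvature assumed in that question. It also follows that Rong's noncollapsing theorem for negative Ricci curvature holds with no diameter bound.

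The main tool is a smooth substitute for the logarithm of the injectivity radius that satisfies a Bochner inequality on the thin part of any manifold with bounded curvature.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the injectivity radius of a random pointed Riemannian manifold. Fix $d\geq 2$, and write $\CM^d$ for the space of isometry classes of pointed, connected, complete Riemannian $d$-manifolds $(M,p)$, with the smooth topology. Its doubly pointed version is $\CM^d_2$. The following definition is taken from Ab\'ert--Biringer \cite{AB}.

\begin{definition}
A Borel probability measure $\mu$ on $\CM^d$ is \emph{unimodular} if every Borel function $f:\CM^d_2\longrightarrow[0,\infty)$ obeys the mass transport principle
\begin{equation}\label{MTP}
\int_{\CM^d}\int_M f(M,p,q)\,dq\,d\mu=\int_{\CM^d}\int_M f(M,q,p)\,dq\,d\mu .
\end{equation}
\end{definition}

We let $M_{<\epsilon}=\{p\in M \mid \inj_M(p)<\epsilon\}$ be the $\epsilon$-thin part of $M$, and $M_{\geq\epsilon}$ its complement. The corresponding subset of $\CM^d$ is written $\{\inj<\epsilon\}$.

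\begin{example}[Finite volume]\label{finvol}
Choosing the base point of a finite volume manifold $M$ uniformly at random gives a unimodular measure, for which $\{\inj<\epsilon\}$ has mass $\vol(M_{<\epsilon})/\vol(M)$.
\end{example}

Our estimates hold for a larger class of measures, studied by Lessa \cite{Lessa}. Let $k_t$ be the minimal heat kernel of $\partial_t-\Delta$ on $M$, where $\Delta=\operatorname{div}\nabla$, and set $P_tf(M,p)=\int_M k_t(p,q)f(M,q)\,dq$. A probability measure $\mu$ on $\CM^d$ is \emph{stationary} if $\int P_tf\,d\mu=\int f\,d\mu$ for all $t>0$ and all bounded Borel $f$.

\begin{example}[Unimodular measures are stationary]\label{stationary}
The heat kernel is a Borel function on $\CM^d_2$. Indeed, it is lower semicontinuous, being the supremum of the Dirichlet heat kernels of smooth compact domains, each of which varies continuously with the metric. It is symmetric, and has total mass one when the Ricci curvature is bounded below. So for unimodular measures concentrated on such manifolds, stationarity is \eqref{MTP} applied to $k_t(p,q)f(M,q)$.
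\end{example}

\subsection{Motivation}

A weak* limit of the measures in Example \ref{finvol} is called a Benjamini--Schramm limit; see \cite{ABBG} for an application to Betti numbers. Under uniform bounds on curvature and its derivatives, such limits exist along subsequences unless mass escapes into ever thinner parts of the manifolds. Ab\'ert and Biringer \cite[\S 5]{AB} rule this out, and so obtain weak* compactness of the space of unimodular probability measures, in two settings: pinched negative curvature, and quotients of a fixed symmetric space of noncompact type. Their first proof relies on the description of the thin part by tubes and cusps. The second is a Borel density argument for invariant random subgroups.

Negative curvature alone is not enough. As observed in \cite{AB}, one can insert a long, thin, almost flat annulus of unit area into a hyperbolic surface. What the two good settings have in common is a negative upper bound on \emph{Ricci} curvature, and the Question in \cite[\S 5.2]{AB} asks whether compactness holds whenever
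\begin{equation}\label{ABquestion}
-a^2\leq K\leq 0,\qquad \Ric\leq -b^2<0,
\end{equation}
and all derivatives of curvature are uniformly bounded. Here, $K$ is sectional curvature. It also asks whether \eqref{ABquestion} forces $\vol(M_{<\epsilon})/\vol(M)$ to tend to zero with $\epsilon$, uniformly in $M$. We will see that both answers are yes, and that the hypothesis $K\leq 0$ can be deleted.

\subsection{History and related papers}

In the locally symmetric setting, Gelander \cite{Gelander} used the compactness of the space of discrete invariant random subgroups to reprove the Kazhdan--Margulis theorem. The strongest estimate we know there is due to Gelander--Levit--Margulis \cite[Theorem 1.2]{GLM}: a discrete stationary random subgroup of a semisimple Lie group without compact factors meets the $\epsilon$-ball around the identity nontrivially with probability $O(\epsilon^\delta)$, for an explicit $\delta>0$. Theorem \ref{main} below is the analogue in variable curvature. Like them, we construct a \emph{Margulis function}, one that is large on the thin part and is contracted there by averaging. Their construction takes place in the ambient Lie group, which has no counterpart here.

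In variable curvature, the results we know beyond the pinched case produce a single thick point. Cao--Cheeger--Rong find one in any closed manifold with $-1\leq K\leq0$ whose Ricci curvature is negative somewhere, see \cite[Corollary 2.4]{RongICM}. With no sign condition on $K$, Rong \cite{Rong} proved that closed manifolds with $K\geq-a^2$ and $\Ric\leq-b^2$ cannot collapse \emph{with bounded diameter}, see also \cite[Theorem 3.9]{RongICM}. He extends Bochner's vanishing theorem for Killing fields to pure F-structures, and the diameter bound is what makes the structure pure. Huang \cite[Appendix]{Huang} gave another proof, using the volume density of the central orbits of a collapsed limit; compare Naber--Tian \cite{NT}.

Several of our ingredients are borrowed. Lemma \ref{bochner} is a regularized form of the Bochner formula for orbit volumes that underlies the papers just mentioned. Displacement functions of small isometries were studied in negative Ricci curvature by Dai--Shen--Wei \cite{DSW}. The calculus of short loops in \S\ref{loopsec} is that of Gromov and Buser--Karcher \cite{BK}, and the principle that the most collapsed directions commute is familiar from Cheeger--Gromov \cite{CG}. Finally, the idea of controlling the shortest vector of a lattice through covolumes of sublattices of all ranks comes from Eskin--Margulis--Mozes \cite{EMM} and Eskin--Margulis \cite{EM}.

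\subsection{Statements of results}

\subsubsection{The thin part and compactness}

Here is the main result. Note that it involves no derivatives of curvature.

\begin{theorem}[Thin parts are polynomially small]\label{main}
There is some $c(d)>0$ such that for all $a,b>0$, the following holds with
$$\alpha=c(d)\,b^2/a^2$$
and some $C=C(d,a,b)$. If $\mu$ is a unimodular, or just stationary, probability measure on $\CM^d$ concentrated on manifolds with $K\geq-a^2$ and $\Ric\leq-b^2$, then
$$\mu\{\inj<\epsilon\}\leq C\epsilon^\alpha\quad\text{for all }\epsilon>0.$$
In particular, $\vol(M_{<\epsilon})\leq C\epsilon^\alpha\vol(M)$ for all such $M$ of finite volume.
\end{theorem}

The lower bound on $K$ cannot be dropped, as one sees by shrinking a closed hyperbolic manifold, and the annuli above show that $\Ric<0$ would not suffice. Our constant $C$ comes from a limiting argument and is not explicit.

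\begin{theorem}[Compactness in negative Ricci curvature]\label{compact}
Fix $b>0$ and a sequence $(c_j)_{j\geq0}$. The unimodular probability measures on $\CM^d$ concentrated on manifolds with $\Ric\leq-b^2$ and $|\nabla^j\Rm|\leq c_j$ for all $j$ form a weak* compact set.
\end{theorem}

Restricting to closed subsets of $\CM^d$, one recovers the two compactness theorems of \cite{AB}, and obtains compactness under \eqref{ABquestion}. The exponent in Theorem \ref{main} has the correct order as $b/a\to0$:

\begin{theorem}[The exponent]\label{sharp}
For $d\geq3$ there is some $C(d)$ such that whenever $b/a$ is sufficiently small, there is a complete, finite volume $d$-manifold $M$ with $K\geq-a^2$, $\Ric\leq-b^2$ and
$$\int_M\inj_M(p)^{-C(d)\,b^2/a^2}\,dp=\infty.$$
So, Theorem \ref{main} fails for every $\alpha>C(d)\,b^2/a^2$.
\end{theorem}

We do not claim that this order is optimal in the smaller class \eqref{ABquestion}.

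\subsubsection{Brownian motion on a single manifold}

Theorem \ref{main} follows from an estimate that holds on each manifold separately, whatever its volume, and from every starting point.

\begin{theorem}[No escape into the thin part]\label{heat}
With $\alpha$ as above, there are $C,\tau>0$ depending only on $d,a,b$ such that if $M$ is complete, $K\geq-a^2$ and $\Ric\leq-b^2$, then for all $p\in M$ and $t,\epsilon>0$,
$$\int_{M_{<\epsilon}}k_t(p,q)\,dq\leq C\epsilon^\alpha\left(1+\frac{e^{-\tau t}}{\inj_M(p)}\right).$$
\end{theorem}

This removes the diameter bound, and compactness, from Rong's theorem.

\begin{corollary}\label{thick}
There is some $\epsilon_0=\epsilon_0(d,a,b)>0$ such that every complete $M$ with $K\geq-a^2$ and $\Ric\leq-b^2$ satisfies $\vol(M)\leq2\vol(M_{\geq\epsilon_0})$. In particular, $M_{\geq\epsilon_0}$ is nonempty, and if it is compact then $M$ has finite volume.
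\end{corollary}

For closed manifolds, the bound on $K$ can be weakened to lower bounds on the Ricci curvature and the conjugate radius, see Corollary \ref{conj}.

\subsubsection{A Bochner inequality for the injectivity radius}

The source of these results is an inequality that needs no sign condition at all. For $\eta>0$, let
$$r_\eta(p)=\sup\{\Ric(e,e)\mid e\text{ is a unit vector based in }B_M(p,\eta)\}.$$

\begin{theorem}[The Bochner inequality]\label{key}
There are $0<c\leq1\leq C$ depending only on $d$, and for each $\eta\in(0,1]$ some $D=D(d,\eta)$, such that every complete $d$-manifold with $|K|\leq1$ admits a smooth function $u:M\longrightarrow\BR$ with the following properties, where $\iota=\min\{1,\inj_M\}$:
\begin{enumerate}
\item $2\log\iota-D\leq u\leq d^{-2}\log\iota+D$,
\item $|\nabla u|\leq D$ and $\Delta u\geq-D$,
\item $\Delta u\geq-2r_\eta-C\eta+c\eta|\nabla u|^2$ wherever $u\leq0$.
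\end{enumerate}
\end{theorem}

One consequence is that Ricci curvature cannot be negative on the very thin part unless it is positive elsewhere. Below, $r^\pm=\max\{\pm r,0\}$.

\begin{theorem}\label{nosign}
Given $\delta>0$, there is some $\epsilon=\epsilon(d,\delta)>0$ such that every stationary probability measure $\mu$ concentrated on manifolds with $|K|\leq1$ satisfies
$$\int_{\{\inj<\epsilon\}}r_\delta^-\,d\mu\leq\int r_\delta^+\,d\mu+\delta.$$
\end{theorem}

For instance, if the Ricci curvature is only negative on average, in the sense that $\int r_\delta\,d\mu\leq-2\delta$, then $\mu\{\inj\geq\epsilon\}\geq\delta/(d-1)$. And when $\Ric\leq0$, mass can escape into the thin part only near points where the Ricci tensor is almost degenerate, as it does in the annuli above.

\subsection{Plan of the paper}

In \S\ref{compactsec} we assume Theorem \ref{key} and deduce its consequences. Sections \ref{loopsec} and \ref{latticesec} contain estimates on short loops and on lattices, which are combined in \S\ref{keysec} to prove Theorem \ref{key}. The examples of Theorem \ref{sharp} are built in \S\ref{sharpsec}.

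From now on, unless we say otherwise, $c,C$ and the constants implicit in $O(\cdot)$ are positive and depend only on $d$. They may change from line to line.

\section{Compactness theorems}\label{compactsec}

\subsection{A Margulis function}

When the Ricci curvature is negative, the gradient term in Theorem \ref{key} allows us to exponentiate $u$.

\begin{proof}[Proof of Theorem \ref{heat}]
Each Ricci curvature is a sum of $d-1$ sectional curvatures, so the hypotheses imply $K\leq(d-2)a^2$. After multiplying the metric tensor by $(d-1)a^2$, we may then assume
$$|K|\leq1,\qquad\Ric\leq-\beta,\qquad\text{where }\beta=\frac{b^2}{(d-1)a^2}\leq1.$$
Apply Theorem \ref{key} with $\eta=\beta/C$, and set $\kappa=c\eta/2\leq\frac12$, where $c,C$ are the constants of that theorem. Wherever $u\leq0$ we have $\Delta u\geq\kappa(1+|\nabla u|^2)$, so the function $F=e^{-\kappa u}$ satisfies
$$\Delta F=\kappa F\,(\kappa|\nabla u|^2-\Delta u)\leq-\kappa^2F.$$
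Elsewhere $F\leq1$, and $\Delta F$ is bounded above by property 2). Hence, for some $D_1=D_1(d,\beta)$, we have $\Delta F\leq\kappa^2(D_1-F)$ on all of $M$.

It follows that $e^{-\kappa^2t}F+(1-e^{-\kappa^2t})D_1$ is a positive supersolution of the heat equation with initial value $F$. Applying the maximum principle on an exhaustion of $M$ by compact domains gives
$$\int_Mk_t(p,q)F(q)\,dq\leq e^{-\kappa^2t}F(p)+D_1.$$
By property 1), we have $F(p)\leq e^D(1+1/\inj_M(p))$, while $F\geq e^{-D}\epsilon^{-\kappa/d^2}$ on $M_{<\epsilon}$. Markov's inequality now proves the theorem with $\alpha=\kappa/d^2$, which is a dimensional multiple of $b^2/a^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Example \ref{stationary}, we may assume $\mu$ is stationary. With the constants of Theorem \ref{heat},
$$\mu\{\inj<\epsilon\}=\int P_t1_{\{\inj<\epsilon\}}\,d\mu\leq\int\min\Big\{1,\,C\epsilon^\alpha\big(1+e^{-\tau t}/\inj_M(p)\big)\Big\}\,d\mu.$$
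Let $t\to\infty$ and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
The curvature conditions define a closed subset of the Polish space $\CM^d$, whose intersection with each $\{\inj\geq\epsilon\}$ is compact by the Cheeger--Gromov theorem, see \cite[\S5]{AB}. So Theorem \ref{main} says that our set of measures is tight, and Prokhorov's theorem makes it precompact. It is closed since weak* limits of unimodular measures are unimodular \cite[\S2]{AB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thick}]
Choose $\epsilon_0$ so that $C\epsilon_0^\alpha\leq\frac12$ in Theorem \ref{heat}. If $f$ is the indicator function of $M_{\geq\epsilon_0}$, then $\liminf_{t\to\infty}P_tf\geq\frac12$ pointwise. We may assume $f\in L^2(M)$. By the spectral theorem, $P_tf$ converges in $L^2$ to the projection of $f$ onto $\ker\Delta$. Since $M$ is complete, this projection is the constant $\vol(M_{\geq\epsilon_0})/\vol(M)$, read as zero if $\vol(M)=\infty$. So this constant is at least $\frac12$.
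\end{proof}

\subsection{Other curvature conditions}

\begin{proof}[Proof of Theorem \ref{nosign}]
Apply Theorem \ref{key} with $\eta\leq\min\{1,\delta\}$ so small that $(C+1)\eta\leq2\delta$. Pick a smooth convex function $\sigma$ that vanishes on $(-\infty,0]$, has $\sigma''\leq\eta/D^2$, and has $\sigma'=1$ on some ray $[Y,\infty)$. By property 1), we can choose $\epsilon=\epsilon(d,\delta)$ so that $-u\geq Y$ on $M_{<\epsilon}$. Then $f=\sigma(-u)$ is nonnegative, and
$$\Delta f\leq\sigma'(-u)(2r_\delta+C\eta)+\eta\leq\Phi,\quad\text{where }\Phi=2\big(r_\delta^+-r_\delta^-1_{\{\inj<\epsilon\}}+\delta\big).$$
Apply Dynkin's formula to Brownian motion stopped on leaving a compact domain, and let the domain exhaust $M$. As $\Phi$ is bounded and $M$ is stochastically complete, we get $0\leq f(p)+\int_0^tP_s\Phi(M,p)\,ds$. Hence $\liminf_{t\to\infty}\frac1t\int_0^tP_s\Phi\,ds\geq0$ pointwise, and Fatou's lemma and stationarity give $\int\Phi\,d\mu\geq0$.
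\end{proof}

\begin{corollary}\label{conj}
Given $d,a,b,r_0$, there are $C',\alpha'>0$ such that every closed $d$-manifold with $-a^2\leq\Ric\leq-b^2$ and conjugate radius at least $r_0$ satisfies $\vol(M_{<\epsilon})\leq C'\epsilon^{\alpha'}\vol(M)$ for all $\epsilon>0$.
\end{corollary}

\begin{proof}
Scale the metric $g$ so that $|\Ric|\leq1$ and $\Ric\leq-\beta$. In this proof, constants may depend on $d,a,b,r_0$. By Dai--Wei--Ye \cite[Theorem 1.1]{DWY}, the Ricci flow $g_t$ starting at $g$ exists for a uniform time, and satisfies $|\Rm|\leq Ct^{-1/2}$ and $|\Ric|\leq2$. The maximum principle for $\partial_t\Ric=\Delta\Ric+\Rm*\Ric$ then gives $\Ric(g_t)\leq-\beta+C\sqrt t$. So for a uniform $t>0$, Theorem \ref{main} applies to $g_t$, and $g_t$ is $2$-bilipschitz to $g$.

It remains to check that for small $\epsilon$, if $\inj_g(p)<\epsilon$ then $\inj_{g_t}(p)\leq4\epsilon$. There is a $g$-geodesic loop at $p$ of length less than $2\epsilon$. If $\inj_{g_t}(p)>4\epsilon$, we can contract it radially in $g_t$-normal coordinates, through based loops of $g$-length at most $16\epsilon$. When this is less than the conjugate radius, the homotopy lifts under the $g$-exponential map at $p$. But the original loop lifts to a segment with distinct endpoints, a contradiction.
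\end{proof}

\section{Short loops}\label{loopsec}

Let $M$ be complete with $|K|\leq1$, and let $p\in M$. Equip the unit ball in $T_pM$ with the pullback metric under $\pi=\exp_p$, and call its center $o$. We recall some standard facts, see \cite[\S4]{CGT} and \cite{BK}. Balls around $o$ of radius at most $\frac14$ are convex, and in them, any two points are joined by a unique geodesic, which is minimizing and depends smoothly on its endpoints.

Set $\rho=10^{-3}$. For each $z\in\pi^{-1}(p)\cap B(o,10\rho)$, there is a unique isometric embedding $\gamma$ of $B(o,100\rho)$ into the unit ball with $\pi\circ\gamma=\pi$ and $\gamma(o)=z$. Let $\Gamma_p$ be the finite set of these maps. It is closed under inverses, and under those products that move $o$ less than $10\rho$, and its nontrivial elements have no fixed points. If $x\in B(o,\rho)$, then $\exp_x$ identifies $B(x,100\rho)$ with the corresponding ball in $T_{\pi(x)}M$. Under this identification, the elements of $\Gamma_{\pi(x)}$ moving the center less than $\rho$ are the elements of $\Gamma_p$ moving $x$ less than $\rho$.

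For $\gamma\in\Gamma_p$ and $x\in B(o,3\rho)$, define the translational and rotational parts
$$v_\gamma(x)=\exp_x^{-1}(\gamma x),\qquad T_\gamma(x)=\mathcal P_{\gamma x\to x}\circ d\gamma_x,$$
where $\mathcal P$ is parallel transport along the geodesic, and set
$$A_\gamma=T_\gamma-I,\qquad\xi_\gamma=(v_\gamma,A_\gamma),\qquad\|\gamma\|_x=|\xi_\gamma(x)|=\big(|v_\gamma(x)|^2+|A_\gamma(x)|^2\big)^{1/2}.$$
Matrices are given the Hilbert--Schmidt norm. When $\|\gamma\|$ is small, one should picture $v_\gamma$ as a Killing field and $A_\gamma$ as its covariant derivative.

\begin{lemma}\label{calculus}
The following hold at each point of $B(o,3\rho)$, for unit vectors $e$.
\begin{enumerate}
\item $\nabla_ev_\gamma=A_\gamma e+O(|v_\gamma|^2)$ and $\nabla_eA_\gamma=O(|v_\gamma|)$. Hence $\|\gamma\|_y\leq C\|\gamma\|_x$ for all $x,y\in B(o,3\rho)$.
\item $\partial_e|v_\gamma|^2=2\langle v_\gamma,A_\gamma e\rangle$. If $\Ric\leq r$ along the geodesic from $x$ to $\gamma x$, then at $x$,
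$$\Delta|v_\gamma|^2\geq2|A_\gamma|^2-2r|v_\gamma|^2-C\|\gamma\|^3.$$
\item $T_{\gamma^{-1}}=T_\gamma^{-1}$ and $v_{\gamma^{-1}}=-T_\gamma^{-1}v_\gamma$. If $\gamma,\delta,\gamma\delta\in\Gamma_p$ and $\ell=|v_\gamma|+|v_\delta|$, then
$$v_{\gamma\delta}=v_\gamma+T_\gamma v_\delta+O(\ell^3),\qquad T_{\gamma\delta}=T_\gamma T_\delta+O(\ell^2).$$
\end{enumerate}
In particular, whenever the product is defined,
\begin{equation}\label{additive}
\xi_{\gamma\delta^{\pm1}}=\xi_\gamma\pm\xi_\delta+O(\|\gamma\|^2+\|\delta\|^2).
\end{equation}
\end{lemma}

\begin{proof}
We drop the subscript $\gamma$ in the first two parts. Let $\sigma:[0,1]\longrightarrow B(o,\frac14)$ be the geodesic from $x$ to $\gamma x$. Moving $x$ along a geodesic with velocity $e$ produces a Jacobi field $J$ along $\sigma$. In a parallel frame, $J(0)=e$, $J(1)=Te$ and $|J''|\leq C|v|^2|J|$, so
$$J(t)=e+tAe+O(|v|^2),\qquad J'(t)=Ae+O(|v|^2).$$
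As $\nabla_ev=J'(0)$, this is the first estimate. Since $d\gamma$ is parallel, $\nabla_eT$ is, up to sign, the composition of $T$ with $\int_0^1\Rm(J,\sigma')\,dt=O(|v|)$. Thus $|\nabla\xi|\leq C|\xi|$, and Gronwall's inequality finishes 1).

The first variation formula gives $\frac12\partial_e|v|^2=\langle v,J(1)-J(0)\rangle=\langle v,Ae\rangle$. Both endpoints of $\sigma$ move along geodesics, so the second variation formula has no boundary term:
$$\tfrac12\nabla^2|v|^2(e,e)=\int_0^1|J'|^2-\langle\Rm(J,\sigma')\sigma',J\rangle\,dt.$$
Here, $\int|J'|^2\geq|J(1)-J(0)|^2=|Ae|^2$. When $e$ runs through an orthonormal basis, the curvature terms add up to $\Ric(\sigma',\sigma')+O(|v|^2\|\gamma\|)$. This proves 2).

The formulas for $\gamma^{-1}$ follow by applying $\gamma^{-1}$ to $\sigma$. For the product, consider the triangle with vertices $x,\gamma x,\gamma\delta x$. Isometries commute with parallel transport, so
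$$T_\gamma T_\delta=\mathcal P_{\gamma x\to x}\,\mathcal P_{\gamma\delta x\to\gamma x}\,d(\gamma\delta)_x.$$
This differs from $T_{\gamma\delta}$ by the holonomy of the triangle, which is $I+O(\ell^2)$. The side from $\gamma x$ to $\gamma\delta x$ has initial velocity $d\gamma(v_\delta)$. By the same holonomy bound, its velocity at any of its points $y$ is taken by $\mathcal P_{y\to x}$ to $T_\gamma v_\delta+O(\ell^3)$. The Jacobi equation gives $d(\exp_x^{-1})_y=\mathcal P_{y\to x}+O(\ell^2)$, and integrating along the side gives the formula for $v_{\gamma\delta}$.
\end{proof}

We cannot differentiate $\|\gamma\|^2$ twice without bounding $\nabla\Rm$, so we use an average in its place. Fix a smooth $\chi:[0,\infty)\longrightarrow[0,1]$ that is $1$ on $[0,\rho^2/4]$ and is supported in $[0,\rho^2)$. For $x\in B(o,\rho)$, let
$$h_\gamma(x)=\int\chi\big(\dist(x,y)^2\big)\,|v_\gamma(y)|^2\,dy.$$

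\begin{lemma}\label{average}
There are $C_0\geq1$ and $\lambda_*\in(0,\rho/2)$, depending only on $d$, such that wherever $\|\gamma\|\leq\lambda_*$,
$$C_0^{-1}\|\gamma\|^2\leq h_\gamma\leq C_0\|\gamma\|^2,\qquad|\nabla h_\gamma|,\ |\Delta h_\gamma|\leq C_0\|\gamma\|^2.$$
\end{lemma}

\begin{proof}
For the upper bounds, differentiate under the integral and use Hessian comparison and Lemma \ref{calculus} 1). For the lower bound, suppose $\|\gamma\|_x\leq s<\rho/2$, and let $w$ be a vector at $x$ with $|w|\leq s$. By Lemma \ref{calculus} 1), the parallel transport of $v_\gamma(\exp_xw)$ to $x$ is
$$v_\gamma(x)+A_\gamma(x)w+O(s^2\|\gamma\|_x).$$
The root mean square of $v_\gamma(x)+A_\gamma(x)w$ over $|w|\leq s$ is at least $cs\|\gamma\|_x$. This is more than twice the error once $s=\lambda_*$ is a small enough dimensional constant.
\end{proof}

Our measure of thinness will be the positive, continuous function
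$$\lambda(p)=\min\big(\{\lambda_*\}\cup\{\|\gamma\|_o\mid1\neq\gamma\in\Gamma_p\}\big).$$

\begin{lemma}\label{lambdainj}
We have $\min\{\lambda_*,2\inj_M(p)\}\leq\lambda(p)\leq C\inj_M(p)^{1/(2d^2)}$.
\end{lemma}

\begin{proof}
A nontrivial $\gamma$ gives a geodesic loop at $p$ of length $|v_\gamma(o)|$, whence the first inequality. For the second, we may assume that $\ell=2\inj_M(p)$ is small. Klingenberg's lemma then gives a nontrivial $\gamma$ with $|v_\gamma(o)|=\ell$. Let $n=\lfloor\ell^{-1/2}\rfloor$. The powers $\gamma,\ldots,\gamma^n$ move $o$ at most $\ell^{1/2}$. None is trivial, since otherwise $\gamma$ would fix the center of mass of the orbit of $o$.

By the pigeonhole principle, there are $0\leq i<j\leq n$ with $|T_{\gamma^i}-T_{\gamma^j}|\leq Cn^{-1/d^2}$ at $o$. Lemma \ref{calculus} 3) shows that $|A_{\gamma^{j-i}}|\leq Cn^{-1/d^2}+C\ell$ there. Hence $\|\gamma^{j-i}\|_o\leq C\ell^{1/(2d^2)}$.
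\end{proof}

\section{Smoothing the minimum of a lattice}\label{latticesec}

If $X$ is a Killing field and $\Ric<0$, then $\log|X|$ is strictly subharmonic. However, $\log\lambda$ resembles a \emph{minimum} of such functions, and it has concave creases wherever the shortest element changes. At a crease there are several independent short elements, and one would rather use the covolume of the lattice they span. In this section, we define a single smooth function that moves between covolumes of different ranks, so slowly that the transitions hardly affect its second derivative.

Fix a smooth nonincreasing $\phi:\BR\longrightarrow[0,1]$ that is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $L\geq1$ and $n=\lceil e^{2L}\rceil$. Suppose $\mathbf q=(q_i)$ is a family of at least $n$ positive numbers, only finitely many of which lie below any given bound. Write $q_{(j)}$ for its $j^{th}$ smallest entry, and define
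$$\theta_t(\mathbf q)=\log\Big(1+\sum_i\phi(e^{-t}q_i)\Big),\qquad U(\mathbf q)=\int_\BR\Big(\phi\big(\theta_t(\mathbf q)/L\big)-1_{\{t<0\}}\Big)\,dt.$$
Roughly, $U$ is an average of the logarithmic scales at which one sees between $e^L$ and $e^{2L}$ entries.

\begin{fact}\label{Ufacts}
We have $\log(q_{(1)}/2)\leq U(\mathbf q)\leq\log q_{(n)}$, and deleting entries larger than $2q_{(n)}$ does not change $U$. On finite families, $U$ is smooth and symmetric, and
$$\partial_iU\geq0,\qquad U(s\mathbf q)=U(\mathbf q)+\log s,\qquad\sum_iq_i\,\partial_iU=1.$$
\end{fact}

\begin{proof}
The term $\phi(\theta_t/L)$ is $1$ when $e^t\leq q_{(1)}/2$ and is $0$ when $e^t\geq q_{(n)}$. In between, it only involves entries that are at most $2q_{(n)}$. It is nondecreasing in each $q_i$, and scaling $\mathbf q$ translates it in $t$. The last identity is the derivative of the one before it.
\end{proof}

Now let $\Lambda$ be a lattice in a real vector space $V$ of dimension $1\leq N\leq d^2$, and let $Q$ be a positive definite quadratic form on $V$. If $G$ is any quadratic form and $W\subset V$ is a subspace, let $\tr_WG$ and $|G|_W$ be the trace and the Hilbert--Schmidt norm of $G|_W$ in a $Q$-orthonormal basis. Write $U'[G]$ and $U''[G]$ for the first two derivatives at $s=0$ of
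$$s\longmapsto U\Big(\big(Q(\xi)+sG(\xi)\big)_{\xi\in\Lambda\smallsetminus0}\Big).$$
The next lemma says that up to errors of order $1/L$, these are the derivatives of a nonnegative combination of the functions $\log\det(Q+sG)|_{W_j}$.

\begin{lemma}\label{lattice}
There are subspaces $W_j\subset V$ with $\dim W_j=j$, and weights $0\leq\omega_j\leq C$, for $j=1,\ldots,N$, such that $\sum_jj\omega_j=1+O(1/L)$ and for every $G$,
\begin{align*}
U'[G]&=\sum_j\omega_j\tr_{W_j}G+O\big(|G|_V/L\big),\\
U''[G]&=-\sum_j\omega_j|G|_{W_j}^2+O\big(|G|_V^2/L\big).
\end{align*}
The constants are independent of $\Lambda$, $Q$ and $L$.
\end{lemma}

\begin{proof}
Set $W_0=0$. Inductively, let $\zeta_j$ be a $Q$-shortest vector in $\Lambda\smallsetminus W_{j-1}$, and let $W_j=W_{j-1}+\BR\zeta_j$. Write $Q(\zeta_j)=e^{t_j}$, so that $t_1\leq\cdots\leq t_N$, and set $t_{N+1}=\infty$. We may assume $|G|_V=1$, in which case $|G(\xi)|\leq Q(\xi)$ for all $\xi$. Below, $\theta_t'$ and $\theta_t''$ are the $s$-derivatives at $0$ of the logarithm of
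$$\Theta_t(s)=\sum_{\xi\in\Lambda}\phi\big(e^{-t}(Q+sG)(\xi)\big).$$

\begin{claim}\label{thetaclaim}
For all $t$, we have $\theta_t',\theta_t''=O(1)$. If $t_j<t<t_{j+1}$ with $j\geq1$, then
$$\theta_t'=-\tfrac12\tr_{W_j}G+O(\varepsilon(t)),\qquad\theta_t''=\tfrac12|G|_{W_j}^2+O(\varepsilon(t)),$$
where $\varepsilon(t)=\sum_{i=1}^Ne^{-|t-t_i|/2}$.
\end{claim}

\begin{proof}
For $i=0,1,2$, the derivative $\Theta_t^{(i)}(0)$ is the sum over $e^{-t/2}\Lambda$ of the function $f_i=\phi^{(i)}(Q)\,G^i$. In the $Q$-norm, $f_i$ is bounded by $C$, is $C$-lipschitz, and is supported in the ball of radius $\sqrt2$. This ball is covered by $C$ balls of radius $\frac12$. Taking differences, we see that none of these contains more points of $e^{-t/2}\Lambda$ than the closed unit ball does. So $|\Theta_t^{(i)}(0)|\leq C\Theta_t(0)$, proving the first assertion.

Given this, we need only prove the second when $\varepsilon(t)$ is less than a small dimensional constant. Then $2e^t<e^{t_{j+1}}$, so only vectors in $W_j$ contribute to the sums. The lattice $e^{-t/2}(\Lambda\cap W_j)$ contains $j$ independent vectors of length at most $\varepsilon(t)$, so its Voronoi cell in $W_j$ has diameter $O(\varepsilon(t))$. If $\nu$ is the volume of this cell, comparing Riemann sums with integrals gives
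$$\nu\,\Theta_t^{(i)}(0)=\int_{W_j}f_i+O(\varepsilon(t))=\mathcal I^{(i)}(0)+O(\varepsilon(t)),$$
where
$$\mathcal I(s)=\int_{W_j}\phi(Q+sG)=\mathcal I(0)\det\big(I+sG|_{W_j}\big)^{-1/2}.$$
Here $c\leq\mathcal I(0)\leq C$, and the first two derivatives of $\log\mathcal I$ at $0$ are $-\frac12\tr_{W_j}G$ and $\frac12|G|^2_{W_j}$. The claim follows.
\end{proof}

Returning to the lemma, we differentiate under the integral:
\begin{align*}
U'[G]&=\frac1L\int\phi'(\theta_t/L)\,\theta_t'\,dt,\\
U''[G]&=\frac1L\int\phi'(\theta_t/L)\,\theta_t''\,dt+\frac1{L^2}\int\phi''(\theta_t/L)\,(\theta_t')^2\,dt.
\end{align*}
We have $\theta_t=0$ for $t\leq t_1-1$, and counting multiples of $\zeta_1$ shows that $\theta_t\geq(t-t_1)/2$. So all the integrands are supported in $[t_1-1,t_1+4L]$. In particular, the term involving $\phi''$ is $O(1/L)$, as is the contribution of $[t_1-1,t_1]$ to the other terms. Define
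$$\omega_j=-\frac1{2L}\int_{t_j}^{t_{j+1}}\phi'(\theta_t/L)\,dt\ \in\ [0,C].$$
Since $\int_\BR\varepsilon(t)\,dt=4N$, Claim \ref{thetaclaim} gives the two formulas in the lemma. Finally, $U'[Q]=1$ by Fact \ref{Ufacts}, so taking $G=Q$ shows $\sum j\omega_j=1+O(1/L)$.
\end{proof}

\section{The proof of Theorem \ref{key}}\label{keysec}

We will apply $U$ to the squared displacements of the short elements of $\Gamma_p$. Only elements with norm comparable to $\lambda(p)$ affect the result, and when $\lambda(p)$ is tiny these commute and look like a piece of a lattice of Killing fields. Lemma \ref{lattice} then reduces the problem to a Bochner formula for the determinant of a family of commuting Killing fields.

There is one complication: this determinant degenerates near an axis of rotation, such as the core of a Margulis tube. We therefore add $\eta h_\gamma$ to each squared displacement, and we start by showing that this costs only $O(\eta)$.

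\subsection{Commuting Killing fields}

Let $W\subset\BR^d\oplus\mathfrak{so}(d)$ be a nonzero subspace, with elements written $\xi=(v_\xi,A_\xi)$, and assume that
\begin{equation}\label{commute}
A_\xi v_\zeta=A_\zeta v_\xi\quad\text{for all }\xi,\zeta\in W.
\end{equation}
Suppose $H,H_1,\ldots,H_d$ are quadratic forms on $W$ with
\begin{equation}\label{Hbounds}
C_0^{-1}|\xi|^2\leq H(\xi)\leq C_0|\xi|^2,\qquad|H_m(\xi)|\leq C_0|\xi|^2.
\end{equation}
Let $e_1,\ldots,e_d$ be the standard basis of $\BR^d$. Given $\eta\in(0,1]$ and $|r|\leq d$, define
\begin{equation}\label{forms}
\begin{aligned}
Q(\xi)&=|v_\xi|^2+\eta H(\xi),\\
G_m(\xi)&=2\langle v_\xi,A_\xi e_m\rangle+\eta H_m(\xi),\\
E(\xi)&=2|A_\xi|^2-2r|v_\xi|^2-C_0\eta|\xi|^2.
\end{aligned}
\end{equation}
These model the function $|v_\gamma|^2+\eta h_\gamma$, its partial derivatives, and a lower bound for its Laplacian. As before, traces and norms of forms are taken relative to $Q$.

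\begin{lemma}[Regularized Bochner formula]\label{bochner}
We have $|E|_W+\sum_m|G_m|_W^2\leq C/\eta$, and
$$\tr_WE-\sum_m|G_m|_W^2\geq-2r\dim W-C\eta+c\eta\sum_m|G_m|_W^2.$$
\end{lemma}

\begin{proof}
Pick a $Q$-orthonormal basis $\xi_i=(v_i,A_i)$ for $W$ that diagonalizes the form $|v_\xi|^2$. Then the $v_i$ are pairwise orthogonal, and
$$g_i:=|v_i|^2=1-\eta H(\xi_i)\in[0,1].$$
Write $v_i=\sqrt{g_i}\,z_i$, where $z_i$ is a unit vector if $g_i>0$ and is zero otherwise. Set $S=\sum_i|\xi_i|^2$. By \eqref{Hbounds}, we have $c\leq S\leq C/\eta$ and $|H_m|_W\leq C_0S$, and similarly $|E|_W\leq CS$.

The trilinear form $\langle A_\xi v_\zeta,v_{\zeta'}\rangle$ is symmetric in $\xi,\zeta$ and antisymmetric in $\zeta,\zeta'$, so it vanishes. That is, each $A_i$ maps the span of the $z_j$ into its orthogonal complement. As $A_i$ is skew, this implies $|A_i|^2\geq2\sum_j|A_iz_j|^2$. Using \eqref{commute} again,
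$$|A_iv_j|^2=\langle A_iv_j,A_jv_i\rangle=\sqrt{g_ig_j}\,\langle A_iz_j,A_jz_i\rangle\leq\tfrac12\big(g_i|A_iz_j|^2+g_j|A_jz_i|^2\big).$$
The form $G_m^0=G_m-\eta H_m$ has matrix entries $-2\langle A_iv_j,e_m\rangle$, so
$$\sum_m|G_m^0|_W^2=4\sum_{i,j}|A_iv_j|^2\leq4\sum_{i,j}g_i|A_iz_j|^2\leq2\sum_ig_i|A_i|^2\leq2S.$$
Adding back $\eta H_m$, and remembering that $\eta S\leq C$ and $S\geq c$, we get
\begin{equation}\label{Gbounds}
\sum_m|G_m|_W^2\leq2\sum_ig_i|A_i|^2+C\eta S^{3/2},\qquad\sum_m|G_m|_W^2\leq CS.
\end{equation}
The first assertion of the lemma follows. Next, $\sum_ig_i=\dim W+O(\eta S)$, so
$$\tr_WE-\sum_m|G_m|_W^2\geq-2r\dim W+2\sum_i(1-g_i)|A_i|^2-C\eta S^{3/2}.$$
The middle term pays for the last one. Indeed, $1-g_i\geq\eta C_0^{-1}|\xi_i|^2$ and $|A_i|^2\geq|\xi_i|^2-1$, so by Cauchy--Schwarz it is at least $\eta(cS^2-CS)$. For a suitable dimensional constant $C'$, the right side above is then at least
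$$-2r\dim W+\eta\big(cS^2-CS^{3/2}\big)\geq-2r\dim W+\eta(S-C').$$
The second inequality in \eqref{Gbounds} finishes the proof.
\end{proof}

\subsection{The function on the thin part}

Fix $\eta\in(0,1]$, and define $U$ using $L=\eta^{-2}$ and $n=\lceil e^{2L}\rceil$. For $\gamma\in\Gamma_p$, set $q_\gamma=|v_\gamma|^2+\eta h_\gamma$. By Lemmas \ref{calculus} and \ref{average}, wherever $\|\gamma\|\leq\lambda_*$ we have
\begin{equation}\label{qbounds}
c\eta\|\gamma\|^2\leq q_\gamma\leq C\|\gamma\|^2,\qquad|\nabla q_\gamma|\leq C\|\gamma\|^2.
\end{equation}
Let $\lambda_0=\lambda_0(d,\eta)<\lambda_*$ be a small positive number, to be decreased as we go. On the open set $\{\lambda<\lambda_0\}\subset M$, define
$$u_0(p)=U\Big(\big(q_\gamma(o)\big)_{\gamma\in\Gamma_p,\ 0<\|\gamma\|_o<\lambda_*}\Big).$$

To see that this makes sense, let $\gamma$ realize $\lambda(p)$. By \eqref{additive}, if $\lambda_0$ is small then $\gamma,\ldots,\gamma^n$ are distinct and nontrivial, with norms at most $2n\lambda(p)<\lambda_*$. So the family has at least $n$ entries, and
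$$c\eta\lambda(p)^2\leq q_{(1)}\leq q_{(n)}\leq Cn^2\lambda(p)^2.$$
By \eqref{qbounds}, there is some $R=R(d,\eta)$ such that all entries with $\|\gamma\|_o\geq R\lambda(p)$ exceed $3q_{(n)}$. Fact \ref{Ufacts} then shows that for $x$ near $o$,
\begin{equation}\label{local}
u_0(\pi(x))=U\big((q_\gamma(x))_{\gamma\in\Sigma}\big),
\end{equation}
where $\Sigma$ is any set of elements with $0<\|\gamma\|_o<\lambda_*$ that includes all those with $\|\gamma\|_o<R\lambda(p)$. In particular, $u_0$ is smooth. Moreover, Fact \ref{Ufacts} and \eqref{qbounds} give
\begin{equation}\label{u0bounds}
|u_0-2\log\lambda|\leq D_0(d,\eta),\qquad|\nabla u_0|\leq\frac C\eta\sum_\gamma q_\gamma\,\partial_\gamma U=\frac C\eta.
\end{equation}

\begin{claim}\label{limitclaim}
There are $c_1,C_1>0$, depending only on $d$, such that if $(M_i,p_i)$ are complete with $|K|\leq1$ and $\lambda_i:=\lambda(p_i)\to0$, then
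$$\liminf_{i\to\infty}\big(\Delta u_0+2r_\eta-c_1\eta|\nabla u_0|^2\big)(p_i)\geq-C_1\eta.$$
\end{claim}

Deferring the proof for a moment, let us finish Theorem \ref{key}. By the claim, after decreasing $\lambda_0$ we have
\begin{equation}\label{u0ineq}
\Delta u_0\geq-2r_\eta-(C_1+1)\eta+c_1\eta|\nabla u_0|^2\quad\text{on }\{\lambda<\lambda_0\},
\end{equation}
in every complete $M$ with $|K|\leq1$. Using \eqref{u0bounds}, choose $Y=Y(d,\eta)$ so that $u_0+Y\leq3$ only where $\lambda\leq\lambda_0/2$. Fix a smooth nondecreasing $\sigma$ with $\sigma(s)=s$ for $s\leq1$ and $\sigma(s)=2$ for $s\geq3$, and let $u=\sigma(u_0+Y)$, extended to $M$ by the constant $2$.

Then $u$ is smooth, and $|u-2\log\lambda|$ is bounded on $M$ in terms of $d$ and $\eta$, so property 1) follows from Lemma \ref{lambdainj}. Property 2) follows from \eqref{u0bounds}, \eqref{u0ineq} and the chain rule. Near any point where $u\leq0$ we have $u=u_0+Y$, so property 3) is \eqref{u0ineq}. \qed

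\subsection{The proof of Claim \ref{limitclaim}}

It is enough to show that any sequence as in the claim has a subsequence along which the inequality holds, so we pass to subsequences freely. Assume that $r_\eta(p_i)\to r$, and identify each $T_{p_i}M_i$ isometrically with $\BR^d$. We do not take a limit of the manifolds, only of the sets
$$\Lambda_i=\big\{\lambda_i^{-1}\xi_\gamma(o)\ \big|\ \gamma\in\Gamma_{p_i}\big\}\subset\BR^d\oplus\BR^{d\times d}.$$

\vspace{2mm}\noindent\emph{The limit lattice.}
Suppose $\gamma\neq\delta$ have norms at most a fixed multiple of $\lambda_i$. Since $\|\gamma\delta^{-1}\|_o\geq\lambda_i$, equation \eqref{additive} shows that the corresponding points of $\Lambda_i$ are at distance at least $1-o(1)$. So we may assume that $\Lambda_i$ converges in the Chabauty topology to a discrete set $\Lambda$. For each $\xi\in\Lambda$, there is a sequence $\gamma_i(\xi)\in\Gamma_{p_i}$ with $\lambda_i^{-1}\xi_{\gamma_i(\xi)}(o)\to\xi$, and any two such sequences eventually agree. By \eqref{additive}, $\Lambda$ is an additive subgroup, and for fixed $\xi,\zeta\in\Lambda$ and large $i$,
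\begin{equation}\label{hom}
\gamma_i(\xi)\,\gamma_i(\zeta)^{\pm1}=\gamma_i(\xi\pm\zeta).
\end{equation}
As $\Lambda$ contains a unit vector, it is a lattice in a nonzero subspace $V$. Orthogonality of $T_\gamma$ means $A_\gamma+A_\gamma^*=-A_\gamma^*A_\gamma$, so in the limit $V\subset\BR^d\oplus\mathfrak{so}(d)$.

By \eqref{hom}, the elements $\gamma=\gamma_i(\xi)$ and $\delta=\gamma_i(\zeta)$ commute for large $i$. Computing $v_{\gamma\delta}=v_{\delta\gamma}$ in two ways with Lemma \ref{calculus} 3), we find
$$A_\gamma v_\delta-A_\delta v_\gamma=O\big((\|\gamma\|+\|\delta\|)^3\big).$$
Dividing by $\lambda_i^2$ and letting $i\to\infty$ gives \eqref{commute} on $\Lambda$, and hence on $V$.

\vspace{2mm}\noindent\emph{The limit forms.}
By Lemma \ref{average} and a diagonal argument, we may assume that the limits
$$H(\xi)=\lim_i\lambda_i^{-2}h_{\gamma_i(\xi)}(o),\qquad H_m(\xi)=\lim_i\lambda_i^{-2}\partial_{e_m}h_{\gamma_i(\xi)}(o)$$
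exist for all $\xi\in\Lambda$. They satisfy \eqref{Hbounds}. By \eqref{additive}, \eqref{hom} and Lemma \ref{calculus} 1), the vector fields $\lambda_i^{-1}v_{\gamma_i(\xi)}$ are bounded on $B(o,\rho)$ for fixed $\xi$, and are additive in $\xi$ up to errors that tend uniformly to zero. Both $h_\gamma(o)$ and $\partial_{e_m}h_\gamma(o)$ are integrals of $|v_\gamma|^2$ over this ball against bounded kernels that do not depend on $\gamma$. So $H$ and the $H_m$ obey the parallelogram law on $\Lambda$, and therefore extend to quadratic forms on $V$. By homogeneity and continuity, \eqref{Hbounds} holds on all of $V$.

Define $Q,G_m,E$ on $V$ by \eqref{forms}, and abbreviate $f_{i,\xi}=\lambda_i^{-2}q_{\gamma_i(\xi)}$. For large $i$, the geodesic from $o$ to $\gamma_i(\xi)o$ projects into $B_{M_i}(p_i,\eta)$. So Lemmas \ref{calculus} 2) and \ref{average} show that at $o$,
\begin{equation}\label{jets}
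f_{i,\xi}\to Q(\xi),\qquad\partial_{e_m}f_{i,\xi}\to G_m(\xi),\qquad\liminf_i\Delta f_{i,\xi}\geq E(\xi).
\end{equation}

\vspace{2mm}\noindent\emph{The Laplacian.}
Let $Z=\{\xi\in\Lambda\mid0<|\xi|\leq R'\}$, where $R'\geq R+1$ is so large that the vectors outside $Z$ play no role in $U'$ and $U''$. For large $i$, we can use $\Sigma=\{\gamma_i(\xi)\mid\xi\in Z\}$ in \eqref{local}. So near $o$, we have $u_0\circ\pi=2\log\lambda_i+U((f_{i,\xi})_{\xi\in Z})$, and
$$\Delta u_0=\sum_{\xi\in Z}\partial_\xi U\,\Delta f_{i,\xi}+\sum_{\xi,\zeta\in Z}\partial_\xi\partial_\zeta U\,\langle\nabla f_{i,\xi},\nabla f_{i,\zeta}\rangle.$$
Since $\partial_\xi U\geq0$, the one-sided bound in \eqref{jets} is enough to conclude that
$$\liminf_i\Delta u_0(p_i)\geq U'[E]+\sum_mU''[G_m],\qquad|\nabla u_0(p_i)|^2\to\sum_mU'[G_m]^2.$$

Take $W_j,\omega_j$ from Lemma \ref{lattice}, and set $X=\sum_j\omega_j\sum_m|G_m|^2_{W_j}$. By Lemma \ref{bochner} applied to $V$, the error terms in the formulas for $U'[E]$ and $U''[G_m]$ are at most $C/(\eta L)=C\eta$. Applying Lemma \ref{bochner} to each $W_j$, and using $\sum j\omega_j=1+O(\eta^2)$, we obtain
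\begin{align*}
U'[E]+\sum_mU''[G_m]&\geq\sum_j\omega_j\Big(\tr_{W_j}E-\sum_m|G_m|_{W_j}^2\Big)-C\eta\\
&\geq-2r-C\eta+c\eta X.
\end{align*}
On the other hand, Lemma \ref{lattice} and Cauchy--Schwarz give
$$\sum_mU'[G_m]^2\leq CX+\frac C{\eta L^2}\leq CX+C.$$
All constants in the last two displays depend only on $d$, so together they prove the claim. \qed

\section{The size of the exponent}\label{sharpsec}

We now prove Theorem \ref{sharp}. The idea is to replace a cusp of a hyperbolic manifold by a torus bundle over a tree-like surface. The fibers shrink just fast enough to make the volume finite and the Ricci curvature negative, while the branching of the surface keeps much of the volume far out in the thin part. Set $k=d-2\geq1$.

\subsection{Opening a cusp}

Fix a finite volume hyperbolic $d$-manifold that has a cusp with torus cross section, say the quotient by a neat finite index subgroup of $SO_0(d,1;\mathbb Z)$. In the cusp, the metric is $dr^2+e^{-2r}g$, with $g$ flat. Letting $g$ vary sufficiently slowly with $r$ through translation invariant metrics, we can keep $K\leq-\frac12$ and arrange that far out, the metric has the form
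$$dr^2+f(r)^2\,d\theta^2+w(r)^2g_T,$$
where $\theta\in\BR/\mathbb Z$, $g_T$ is a flat metric on the torus $T^k$, and $f,w$ are multiples of $e^{-r}$. Shift $r$ so that this holds near $r=-3$.

For arbitrary positive $f,w$, the curvature operator of such a metric is diagonal, with eigenvalues among $-f''/f$, $-w''/w$, $-f'w'/(fw)$ and $-(w'/w)^2$. Discard the region $r>0$, and redefine $f,w$ on $[-3,0]$, keeping them positive and unchanged near $-3$, so that
\begin{enumerate}
\item $f',w'<0$ and $f'',w''>0$ on $[-3,0)$,
\item $f=\ell\cosh r$ on $[-1,0]$, for some small $\ell>0$,
\item all derivatives of $w$ vanish at $0$.
\end{enumerate}
After rescaling $g_T$, we can assume $w(0)=1$. The curvature is negative where $r<0$, and is bounded away from zero outside the region $-\frac12<r\leq0$.

The annulus $[-1,0]\times\BR/\mathbb Z$ with metric $dr^2+f^2d\theta^2$ is a hyperbolic collar, ending in a geodesic of length $\ell$. Fix a hyperbolic two-holed torus and a hyperbolic pair of pants, all of whose boundary curves are geodesics of length $\ell$. A \emph{block} is a chain of $m$ copies of the two-holed torus, followed by one pair of pants. Attach a block to the collar, attach a new block to each free cuff of its pair of pants, and continue forever, using fixed gluing maps. The result is a hyperbolic surface $\Omega$ with boundary $\{r=-1\}$, whose geometry is bounded independently of $m$. Extend $w$ to $\Omega$ by the constant $1$, and let $M$ be the manifold obtained by extending the collar times $T^k$ to $\Omega\times T^k$.

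\subsection{Shrinking the fibers}

Given $0<\beta<1$, let $y:\Omega\longrightarrow(0,1]$ be the solution of
$$\Delta y=\beta y,\qquad y|_{\partial\Omega}=1,$$
obtained as the increasing limit of the solutions $y_j$ on a compact exhaustion that vanish on the new boundary components. By the divergence theorem, $\beta\int y_j$ is at most the flux of $y_j$ through $\partial\Omega$, which is bounded. So $\int_\Omega y<\infty$.

\begin{claim}\label{slow}
As $m\to\infty$ and $\beta\to0$, we have $\sup_\Omega(|\nabla y|+|\nabla^2y|)/y\to0$.
\end{claim}

\begin{proof}
Otherwise, the quotient is bounded below at points $x_i\in\Omega_i$, where $m_i\to\infty$ and $\beta_i\to0$. A subsequence of $(\Omega_i,x_i)$ converges to a surface made of at most three infinite chains and a compact piece. This surface has linear volume growth, so it is parabolic. If $x_i$ stays near $\partial\Omega_i$, then by Schauder estimates the solutions subconverge in $C^2_{loc}$, up to the boundary, to a bounded harmonic function with boundary value $1$. If not, we divide them by their values at $x_i$, and Harnack's inequality and Schauder estimates give a positive harmonic limit on a surface without boundary. In both cases parabolicity forces the limit to be constant, a contradiction.
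\end{proof}

Fix a smooth cutoff $\psi$ on $\Omega$ that is $0$ for $r\leq-\frac34$, and is $1$ for $r\geq-\frac12$ and outside the collar. Give $\Omega\times T^k\subset M$ the metric
$$g_\Omega+z^{2/k}g_T,\qquad z=w^k+\psi\cdot(y-1).$$
When $m$ is large and $\beta$ is small, Claim \ref{slow} shows that $z$ is $C^2$-close to $w^k$ on the collar, while $z=y$ outside it. Hence $M$ is complete, has finite volume, and has $|K|\leq C$. Outside the region where $\psi=1$, it still has $K\leq-c$.

The Ricci tensor of the warped product has no mixed terms. It equals
$$-g_\Omega-kz^{-1/k}\nabla^2z^{1/k}$$
horizontally, and equals $-\Delta z/(kz)$ on vertical unit vectors. As $\nabla^2w\geq0$, Claim \ref{slow} lets us assume the horizontal part is at most $-\frac12g_\Omega$. Where $\psi=1$, we have $\Delta z=\Delta w^k+\beta y\geq\beta y\geq c\beta z$. So, we can fix $m=m(d)$ such that for all small $\beta$,
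\begin{equation}\label{examplecurv}
|K|\leq C,\qquad\Ric\leq-c\beta\quad\text{on }M.
\end{equation}

\subsection{The volume of the thin part}

With $m$ fixed, there is some $\nu=\nu(d)>0$ such that
\begin{equation}\label{poincare}
\int_\Omega|\nabla\varphi|^2\geq\nu\int_\Omega\varphi^2\quad\text{for all }\varphi\in H^1(\Omega),
\end{equation}
with no boundary condition. To see this, count the collar as part of the first block. The blocks are indexed by the vertices $x$ of a rooted binary tree; let $\varphi_x$ be the mean of $\varphi$ on block $x$, and let $x'$ be the parent of $x$. Each vertex has two children, so the triangle inequality in $\ell^2$ gives
$$\sum_{x\neq\text{root}}(\varphi_{x'}-\varphi_x)^2\geq(\sqrt2-1)^2\sum_x\varphi_x^2.$$
The Poincar\'e inequality on unions of two adjacent blocks bounds both the left side and $\sum_x\int_{\text{block }x}(\varphi-\varphi_x)^2$ by a multiple of $\int|\nabla\varphi|^2$, and \eqref{poincare} follows.

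Set $s=\beta/\nu$, which we may assume is less than $1$. We claim that $\int_\Omega y^{1-s}=\infty$. If not, then since $|\nabla\log y|$ is bounded, the divergence theorem applies to
$$\Delta y^{1-s}=(1-s)\,y^{1-s}\big(\beta-s|\nabla\log y|^2\big).$$
The outward flux through $\partial\Omega$ is nonnegative, as $y$ attains its maximum there. So,
$$\beta\int y^{1-s}\geq s\int y^{1-s}|\nabla\log y|^2\geq4s\int\big|\nabla y^{(1-s)/2}\big|^2\geq4\beta\int y^{1-s}$$
by \eqref{poincare}, which is absurd.

Finally, if $p\in M$ lies over a point $x\in\Omega$ at distance at least $1$ from the collar, then $\vol B_M(p,1)\leq Cy(x)$. Since $|K|\leq C$, volume comparison gives $\min\{1,\inj_M(p)\}^d\leq Cy(x)$. The fiber over $x$ has volume proportional to $y(x)$, so the divergence of $\int y^{1-s}$ implies that of $\int_M\min\{1,\inj_M\}^{-ds}$. As $M$ has finite volume,
$$\int_M\inj_M(p)^{-d\beta/\nu}\,dp=\infty.$$
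In view of \eqref{examplecurv}, this proves Theorem \ref{sharp} when $a^2=C$ and $b^2=c\beta$, and the general case follows by scaling. \qed

\end{document}
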